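\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Stein's method for MaxWeight without complete resource pooling:\\ the steady-state limit and its optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the heavy-traffic steady-state law of the MaxWeight policy, and the exact order of the approximation error, without assuming complete resource pooling. Consider a generalized switch with bounded inputs at distance $\eps$ from the boundary of its capacity region. Its stationary queue-length vector, scaled by $\eps$, is at Wasserstein distance of order exactly $\eps$ from the stationary law of a reflected Brownian motion in a polyhedral cone. The cone may have any dimension and any number of facets, and the covariance may be any nondegenerate matrix. In particular, the mean of every individual queue is predicted to within a bounded number of jobs. The explicit law that Jhunjhunwala and Maguluri derived for the input-queued switch under a conjecture follows unconditionally. The main step is a multidimensional Stein factor bound. Higher derivatives of the solution to the Poisson equation may blow up at the corners of the cone, but we show that their averages under the stationary law of the queue stay bounded.
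\end{abstract}

\section{Introduction}

A heavy-traffic approximation replaces the stationary law of a queueing system by that of a diffusion. Stein's method, in the generator form of Barbour (1990) and G\"otze (1991), is the main tool for measuring what is lost; see Gurvich (2014) and Braverman and Dai (2017). Braverman (2022) identifies what limits its reach. One needs bounds on derivatives of the solution to a Poisson equation, called Stein factors. These are hard to obtain in several dimensions, and reflecting boundaries and state-space collapse add to the difficulty. He proposes starting from the Poisson equation of the queue, and works out the $M/M/1$ case. The present paper treats a family of models in which all three difficulties occur together.

In each time slot, the MaxWeight policy of Tassiulas and Ephremides (1992) uses a feasible schedule that has the largest inner product with the queue-length vector $q$. As the distance $\eps$ to the boundary of the capacity region shrinks, $q$ grows like $1/\eps$ and stays near a polyhedral cone $K$. When $K$ is a ray, a condition called complete resource pooling (CRP), the limit law is exponential. CRP fails when there are several bottlenecks. For the $n\times n$ input-queued switch with all ports saturated, $K$ has dimension $2n-1$ and $n^2$ facets. Without CRP, the steady-state results we know of give certain linear combinations of the mean queue lengths or, for special models, a description of the limit law with no rate.

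Our main result, Theorem~\ref{thm:main}, is that
\[
c\,\eps\ \le\ d_W(\eps q,Z)\ \le\ C\eps
\]
for every generalized switch with bounded inputs and nondegenerate noise. Here $Z$ has the stationary law of a Brownian motion with normal reflection in $K$, and $d_W$ is the Wasserstein distance.

Let us describe the argument. Let $f$ solve the Poisson equation of the diffusion for a Lipschitz test function. Comparing generators bounds the error by $\eps$ times averages of third derivatives of $f$ in the interior of $K$ and of second derivatives near its boundary. Pointwise bounds cannot be expected. Even for isotropic noise in an obtuse planar wedge of angle $\phi$, the solution generally contains a term of order $|x|^{\pi/\phi}$, whose second derivatives are unbounded. We prove instead that
\begin{equation}\label{eq:informal}
\sum_{r}r^{-2}\,\E\big[\text{oscillation of $\nabla f$ within distance $r$ of $\eps q$};\ \eps q\text{ is within $r$ of two facets}\big]\le C,
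\end{equation}
where $r$ runs over the dyadic scales between $\eps$ and $1$.

Two effects compete in \eqref{eq:informal}: how often the process visits a corner, and how much of a small perturbation made there survives. Neither is explicit, but both are governed by the probability of escaping from the corner. If escape is unlikely, there are many visits, and a perturbation is very likely to be erased. If escape is likely, there are few visits. The escape probability therefore cancels from the product. Moreover, on its way out the process has a chance at every scale to touch all the nearby facets, and this contracts the perturbation. That gives a power gain, which makes the sum converge.

We only ever couple two copies of the diffusion, so the misalignment of four coupled copies described by Braverman (2022, Section~4) does not arise. The gain is needed only over a fixed ratio of scales, so Donsker's theorem is enough to transfer it to the queue.

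Section~\ref{sec:model} gives the model, the main result and some preliminary lemmas. Section~\ref{sec:stein} states the Stein factor bound and deduces the theorem from it. Section~\ref{sec:corner} proves the bound, and Section~\ref{sec:conclusion} concludes. The preliminary lemmas are proved in the appendix.

\subsection{Related Work on MaxWeight and Derivative Bounds}

Stolyar (2004) introduced the generalized switch and proved a process-level limit under CRP. For steady-state results under CRP see Eryilmaz and Srikant (2012) and, by Stein's method, Zhou and Shroff (2020). Without CRP, Shah and Wischik (2012) proved multiplicative state-space collapse, and Kang and Williams (2012) proved a process-level reflected Brownian limit for the input-queued switch.

In steady state, Maguluri and Srikant (2016) found the limit of the mean total queue length in that switch. Hurtado-Lange and Maguluri (2022) obtained certain linear combinations of the means in a generalized switch, and showed that their drift equations do not determine the individual means. Hurtado-Lange et al.\ (2022) bounded the error in such combinations by $O(\log(1/\eps))$. Jhunjhunwala and Maguluri (2022) derived a functional equation for the limiting Laplace transform in the input-queued switch. Assuming that its solution is unique, they obtained an explicit law in the case of equal variances. Varma et al.\ (2026) survey this transform method. For the input-queued switch, convergence without a rate is what one would expect from combining the work of Kang and Williams with steady-state moment bounds. What we add is the limit for every generalized switch, with the sharp rate.

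Little has been published on higher Stein factors for multidimensional reflected Brownian motion. Braverman and Scully (2024) list them as an open problem even for two queues in tandem. That problem has a different reflection structure, and we do not treat it. First derivatives of reflected flows are described by products of projections (Andres 2009, Burdzy 2009), and Lu and Zhu (2026) use first derivatives of the flow to study the basic adjoint relationship.

We borrow several tools. The contraction and stability estimates for normal reflection are due to Tanaka (1979). The state-space collapse argument follows Eryilmaz and Srikant (2012) and Hajek (1982). Viewing the queue as a perturbed Skorokhod problem follows Kang and Williams (2007). Coupling by a change of drift is from Arnaudon et al.\ (2006). Step~2 of Proposition~\ref{prop:cone} is a version of the classical Carleson estimate, and iterating a gain obtained by compactness at a fixed ratio of scales is in the spirit of Avellaneda and Lin (1987).

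\subsection{Notation}
We write $B(x,r)$ for the closed Euclidean ball, $\|\cdot\|_j$ for the $L^j$ norm of a random variable, and $[\cdot]_{1/2}$ for the H\"older seminorm of order $1/2$. A number is \emph{dyadic} if it is an integer power of $2$. The Wasserstein distance is $d_W(U,V)=\sup|\E h(U)-\E h(V)|$, over $1$-Lipschitz $h$. We write $A\lesssim A'$ for $A\le CA'$. Positive constants $c,C$ may change from line to line. They may depend on the model and on the order of a moment. They never depend on $\eps$, on the test function, or on the scale parameters $r$ and $L$, unless a subscript says so.

\section{The Generalized Switch and Its Diffusion Approximation}\label{sec:model}

\subsection{The Model and the Main Result}
There are $N$ queues. In slot $k$ the scheduler observes an environment state $m(k)$ and picks a schedule from a finite nonempty set $\mathcal S(m(k))\subset\Z^N$:
\[
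s(k)\in\arg\max_{s\in\mathcal S(m(k))}\ip{q(k)}{s},\qquad q(k+1)=\big(q(k)+a(k)-s(k)\big)^+ .
\]
Ties are broken by any fixed, possibly randomized, rule depending on $q(k)$ and $m(k)$. Put
\[
\varphi_m(x)=\max_{s\in\mathcal S(m)}\ip xs,\qquad \varphi(x)=\E\varphi_{m(0)}(x).
\]
We consider a family of such systems indexed by $\eps>0$.

\begin{itemize}
\item[(A1)] The pairs $(a(k),m(k))$ are i.i.d. The vector $a(k)\in\Z^N$ is bounded uniformly in $\eps$. The state $m(k)$ takes finitely many values, each with positive probability, and its law does not depend on $\eps$.
\item[(A2)] $\E a(k)=\nu-\eps\theta$, where $\varphi(x)\ge\ip\nu x$ for all $x\in\R^N_+$. The cone $K=\{x\in\R_+^N:\varphi(x)=\ip\nu x\}$ is not $\{0\}$, and $\ip\theta x>0$ on $K\setminus\{0\}$.
\end{itemize}
In a scheduling problem, (A2) says that $\nu$ is on the boundary of the capacity region. Taking $\theta=\nu>0$ gives the usual load $1-\eps$. We allow negative entries in $a$ and $s$, so join-the-shortest-queue routing with compatibility constraints is also covered. In that case $m$ lists the arriving jobs, $-s$ is their assignment to queues, and $-a$ is the offered service.

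The set $K$ is a convex polyhedral cone. Let $H$ be its linear span and $P$ the orthogonal projection onto $H$. The convex functions $\varphi_m$ have an average that is linear on $K$, so each of them is linear on $K$. Thus $\varphi_m(x)=\ip{b_m}{x}$ on $K$ for some $b_m\in H$, and $\E b_{m(0)}=P\nu$.
\begin{itemize}
\item[(A3)] The covariance of $\xi_k=Pa(k)-b_{m(k)}$ is $\Sigma+O(\eps)$, with $\Sigma$ positive definite on $H$.
\end{itemize}

From now on we work in $H$. Write $K=\{x\in H:\ip{v_i}{x}\ge0,\ 1\le i\le F\}$, where $v_i$ is the inward unit normal of the $i$th facet. Let $\Pi$ be the nearest-point projection onto $K$, and let $\bar\theta=P\theta$. The diffusion is
\[
Z_t=Z_0+W_t-\bar\theta t+Y_t\in K .
\]
Here $W$ is a Brownian motion with covariance $\Sigma$. The process $Y$ is continuous and of locally bounded variation, and $dY_t$ lies in the cone generated by the normals of the facets containing $Z_t$. This equation has a unique solution (Tanaka 1979). Its interior generator is
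\[
\G f=\tfrac12\tr(\Sigma\nabla^2f)-\ip{\bar\theta}{\nabla f}.
\]
By Lemma~\ref{lem:poisson} below, the process has a unique stationary law $\pi$. Let $Z\sim\pi$.

\begin{theorem}\label{thm:main}
Assume (A1)--(A3). There are $\eps_0,c,C>0$ such that for $\eps\le\eps_0$ the queue-length chain has a stationary distribution, and if $q$ has any stationary distribution, then
\[
c\,\eps\le d_W(\eps q,Z)\le C\eps .
\]
In particular, $|\E q_j-\eps^{-1}\E Z_j|\le C$ for every queue $j$.
\end{theorem}

The limit is explicit when the noise is isotropic.

\begin{corollary}\label{cor:switch}
(a) If $\Sigma=\sigma^2I$ on $H$, then $Z$ has density proportional to $\exp(-2\ip\theta x/\sigma^2)$ on $K$.

(b) Consider the $n\times n$ input-queued switch, whose schedules are the permutation matrices. Let the bounded arrivals have mean $(1-\eps)\nu$ and covariance $\sigma^2I+O(\eps)$, where $\sigma>0$ and $\nu$ is doubly stochastic with positive entries. Let $\Upsilon_1,\dots,\Upsilon_{2n}$ be i.i.d.\ exponential with mean $\sigma^2/2$. Then
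\[
d_W\Big(\eps q,\ \big(\Upsilon_i+\Upsilon_{n+j}-2\min_{l\le 2n}\Upsilon_l\big)_{i,j\le n}\Big)\le C\eps,\qquad \E q_{ij}=\Big(1-\frac1{2n}\Big)\frac{\sigma^2}{\eps}+O(1).
\]
\end{corollary}
The law in (b) is the one obtained conditionally by Jhunjhunwala and Maguluri (2022). The corollary is proved in Appendix~\ref{app:cor}.

\subsection{The Prelimit as a Reflected Random Walk}
Throughout, $\eps$ is small and the chain is stationary. Let $\F_k$ be the history before slot $k$. For a large constant $C_0$, put
\[
X_k=\eps Pq(k),\qquad D_k=C_0\,\eps\,\big(1+\dist(q(k),K)\big),\qquad (X,D)=(X_0,D_0).
\]
One step of the chain corresponds to time $\eps^2$ for the diffusion. The next lemma contains everything we use about MaxWeight.

\begin{lemma}\label{lem:walk}
Stationary distributions exist, and each satisfies $\E|\eps q|\lesssim1$. Moreover,
\begin{equation}\label{eq:walk}
X_{k+1}=X_k+\eps\xi_k+\eps\sum_{i}y_{k,i}v_i ,
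\end{equation}
where $\xi_k$ is bounded, independent of $\F_k$, and has mean $-\eps\bar\theta$. The following hold.
\begin{itemize}
\item[(a)] $0\le y_{k,i}\lesssim1$, and $y_{k,i}=0$ unless $\ip{v_i}{X_k}\le D_k$.
\item[(b)] Each of $|\eps q(k)-\Pi X_k|$, $|X_k-\Pi X_k|$, $|\eps\xi_k|$ and $|X_{k+1}-X_k|$ is at most $D_k$.
\item[(c)] $D_k/\eps$ has bounded increments. There are $c,c',d_0>0$ such that $\E[e^{cD_{k+1}/\eps}\mid\F_k]\le(1-c')e^{cD_k/\eps}$ whenever $D_k>d_0\eps$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:disp}
Let $\eps\le r\le1$ and $n=\lfloor r^2/\eps^2\rfloor$. Put
\[
D^*=\max_{k\le n}D_k,\qquad U=D^*+\max_{k\le n}|X_k-X_0|+\eps\sum_{k<n}\sum_iy_{k,i}.
\]
Conditionally on $\F_0$, for every $j\ge1$ we have $\|D^*\|_j\lesssim D+\eps\log(2+n)$ and $\|U\|_j\lesssim r+D$.
\end{lemma}

Call $w:H\to[0,\infty)$ \emph{tempered at scale $r$} if $w(x')\le C(1+|x-x'|/r)^pw(x)$ for all $x,x'$. Implied constants may depend on $C$ and $p$, which will always be absolute constants. The next lemma says that state-space collapse, and the smallness of boundary layers, survive weighting by such functions.

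\begin{lemma}\label{lem:weights}
Let $w$ be tempered at scale $r\in[\eps,1]$. For $j\ge0$, $s\ge\eps$ and any facet $i$:
\begin{itemize}
\item[(a)] $\E[w(X)(D/\eps)^j]\lesssim\E w(X)$;
\item[(b)] $\E[w(X);\,|\ip{v_i}{X}|\le s]\lesssim (s/r)\,\E w(X)$;
\item[(c)] $\E[w(X)\,D/\eps;\,|\ip{v_i}{X}|\le 200D]\lesssim(\eps/r)\,\E w(X)$.
\end{itemize}
\end{lemma}

\subsection{The Diffusion and Its Poisson Equation}
For a set $I$ of facets, let $P_I$ be the orthogonal projection onto $\mathrm{span}\{v_i:i\in I\}$. Let $K_I$ be the cone in that span cut out by $\ip{v_i}{z}\ge0$, $i\in I$. It is pointed, has nonempty interior, and has one facet for each $i\in I$. As long as $Z$ touches only facets in $I$, the process $P_IZ$ is a normally reflected Brownian motion in $K_I$, and $Z-P_IZ$ moves freely.

\begin{lemma}\label{lem:rbm}
Let $\zeta$ be a normally reflected Brownian motion in $K$ or $K_I$, driven by the projection of $W_t-\bar\theta t$ or of $W_t$. In the first case assume $t\le1$. The following hold uniformly in the starting point.
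\begin{itemize}
\item[(a)] The distance between two solutions with the same driving path does not increase.
\item[(b)] The maximal displacement and the total variation of the push on $[0,t]$ have $L^j$ norm $\lesssim\sqrt t$.
\item[(c)] The expected time in $[0,t]$ spent within $s$ of any given hyperplane is $\lesssim s\sqrt t$.
\item[(d)] The laws of $\zeta_t$ from two starting points $z,z'$ differ by $\lesssim|z-z'|/\sqrt t$ in total variation.
\end{itemize}
\end{lemma}

Fix the driving path, and let $\phi_{s,t}$ map the position at time $s$ to the position at time $t$. Define
\[
\ell(s,t)=\limsup_{z\to\zeta_s}\frac{|\phi_{s,t}(z)-\zeta_t|}{|z-\zeta_s|}.
\]
This is the fraction of a small perturbation that survives from $s$ to $t$. By (a), $\ell\le1$. Also $\ell(s,u)\le\ell(s,t)\ell(t,u)$ for $s\le t\le u$.

\begin{lemma}\label{lem:tour}
There is $\lambda<1$ with the following properties.
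\begin{itemize}
\item[(a)] For the process $Z$, $\Prob_x(\ell(0,1)\le\lambda)$ is bounded away from zero on bounded subsets of $K$.
\item[(b)] Let $|I|\ge2$, let $\zeta$ be the driftless process in $K_I$, and let $O$ be an open ball about an interior point of $K_I$ of norm $2$. Start from any point of norm $1$. With probability bounded away from zero, $\zeta$ reaches norm $2$ before norm $1/2$, it does so inside $O$, and $\ell\le\lambda$ over that time interval.
\end{itemize}
\end{lemma}

For a smooth $1$-Lipschitz function $h$ on $H$, let
\[
f(x)=\int_0^\infty\big(\E_xh(Z_t)-\E h(Z)\big)\,dt,\qquad x\in K.
\]
Let $\delta(x)$ be the smallest of the numbers $\ip{v_i}{x}$. Let $\varrho(x)$ be the minimum of $1$ and the second smallest of them, with $\varrho\equiv1$ if $F=1$. So $\delta$ measures the distance to the boundary, and $\varrho$ the distance to the corners. For $x\in K$ define
\begin{align*}
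\omega(x,r)&=\sup\{|\nabla f(z)-\nabla f(z')|:\ z,z'\in B(x,r)\cap\operatorname{int}K\},\\
\Omega(x,r)&=\big(\omega(x,r)+r(1+r+|x|)\big)\,1(\varrho(x)\le r).
\end{align*}

\begin{lemma}\label{lem:poisson}
The diffusion has a unique stationary law. The function $f$ is finite, and $f(Z_t)+\int_0^t(h(Z_s)-\E h(Z))ds$ is a martingale. The function $f$ is smooth in the interior of $K$ and $C^{2,1/2}$ up to the relative interior of each facet. It satisfies
\[
\G f=\E h(Z)-h,\qquad \ip{v_i}{\nabla f}=0\text{ on facet }i,\qquad|\nabla f(x)|\lesssim1+|x| .
\]
If $r$ is dyadic and $0<\varrho(x)\le r<2\varrho(x)$, then on $B(x,\varrho(x)/4)\cap K$,
\begin{equation}\label{eq:schauder}
|\nabla^2f|+r^{1/2}[\nabla^2f]_{1/2}\lesssim\Omega(x,r)/r .
\end{equation}
\end{lemma}

\section{Stein Factor Bounds for the Generalized Switch}\label{sec:stein}

For $x\in H$, let
\[
w_r(x)=\sum_{k\ge0}8^{-k}\,\Omega(\Pi x,2^kr).
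\]
The sum is finite because $\Omega(x,r)\lesssim(1+r)(1+r+|x|)$. The function $\Omega$ increases in $r$, and $\Omega(x',r)\le\Omega(x,r+|x-x'|)$. Hence $w_r$ is tempered at scale $r$ with exponent $3$, and
\begin{equation}\label{eq:dom}
\Omega(\Pi x,R)\lesssim(R/r)^3\,w_r(x),\qquad R\ge r.
\end{equation}
The following is the precise form of \eqref{eq:informal}. It is proved in Section~\ref{sec:corner}.

\begin{proposition}\label{prop:stein}
Uniformly over smooth $1$-Lipschitz $h$ and small $\eps$,
\[
\sum_{r\text{ dyadic},\ \eps\le r\le1}r^{-2}\,\E w_r(X)\lesssim1 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $x=\Pi X$, $X'=X_1$, $\xi=\xi_0$ and $y=\sum_iy_{0,i}v_i$. Let $h_0$ be $1$-Lipschitz. Let $T_t$ be the semigroup of the unreflected process on $H$ with generator $\G$, and put $h=T_{\eps^2}h_0$. Then $|h-h_0|\lesssim\eps$ on $H$, and
\[
\|\nabla^jT_th\|_\infty\lesssim(t+\eps^2)^{(1-j)/2},\qquad j\ge1 .
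\]
Lemmas~\ref{lem:walk}(b) and \ref{lem:weights}(a) give $\E|\eps q-x|\lesssim\eps$. So for the upper bound it suffices to show that $|\E h(x)-\E h(Z)|\lesssim\eps$.

\emph{Step 1: the free part of $f$.} Let $f_0=\int_0^1T_th\,dt$ and $f_1=f-f_0$. Then $\G f_1=\E h(Z)-T_1h$, and
\begin{equation}\label{eq:f0}
|\nabla^2f_0|+[\nabla^2f_0]_{1/2}\lesssim1,\qquad|\nabla^3f_0|\lesssim\log(1/\eps),\qquad|\nabla^4f_0|\lesssim1/\eps .
\end{equation}
We claim that
\begin{equation}\label{eq:f0mean}
|\E\nabla^3f_0(X)|\lesssim1 .
\end{equation}
Take expectations in \eqref{eq:walk} and pair with an interior point of $K$. This gives $\E\sum_iy_{0,i}\lesssim\eps$. For smooth $g$ with bounded derivatives, Taylor expansion of the identity $\E g(X')=\E g(X)$ then gives
\[
|\E\G g(X)|\lesssim\|\nabla g\|_\infty+\eps\|\nabla^2g\|_\infty+\eps\|\nabla^3g\|_\infty .
\]
Apply this to a third partial derivative $g$ of $T_sh$, for which $\partial_sg=\G g$, and integrate over $s\in[t,1]$. We obtain
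\[
|\E\nabla^3T_th(X)|\lesssim(t+\eps^2)^{-1/2}+\eps(t+\eps^2)^{-3/2}.
\]
Integrating over $t\in[0,1]$ proves \eqref{eq:f0mean}.

\emph{Step 2: generator comparison.} Define
\[
\mathcal E=\eps^{-2}\,\E\big[f(\Pi X')-f(\Pi X)\mid\F_0\big]-\big(\E h(Z)-h(x)\big).
\]
The increment of $f\circ\Pi$ is integrable, so by stationarity $\E\mathcal E=\E h(x)-\E h(Z)$. We split the state space into three regions. In the first two, $r$ denotes the dyadic number with $\varrho(x)\le r<2\varrho(x)$. Then $\eps\le r\le1$. We put $\Lambda=\Omega(x,r)/r$, so that $1+|x|\le\Lambda\le w_r(X)/r$.

\emph{The bulk: $\varrho(x)>100D$ and $\delta(x)>100D$.} Here $X=x$, $y=0$ and $X'=x+\eps\xi\in K$. Put $d=\min(\delta(x),\varrho(x))$. By \eqref{eq:schauder} and \eqref{eq:f0}, $|\nabla^2f_1|\lesssim\Lambda$ on $B(x,d/4)$, and the oscillation of $\nabla^2f_1$ there is $\lesssim\Lambda(d/r)^{1/2}$. Also $\G\nabla^2f_1=-\nabla^2T_1h$ is bounded. The interior gradient estimate therefore gives $|\nabla^3f_1|\lesssim\Lambda(rd)^{-1/2}$ on $B(x,d/8)$.

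Expand $f_1$ to second order and $f_0$ to third order. Since $\E\xi=-\eps\bar\theta$ and $\E\xi\xi^{\mathsf T}=\Sigma+O(\eps)$,
\[
\mathcal E=\frac\eps6\,\E\big[\nabla^3f_0(X)[\xi,\xi,\xi]\mid\F_0\big]+O\Big(\eps\,r^{-2}w_r(X)\big(1+(r/\delta(x))^{1/2}\big)\Big).
\]
By Lemma~\ref{lem:weights}(a) and (c) with $w\equiv1$, the complement of the bulk has probability $\lesssim\eps$. So by \eqref{eq:f0} and \eqref{eq:f0mean}, the first term contributes $O(\eps+\eps^2\log(1/\eps))$ to $\E\mathcal E$. For the second term, fix $r$ and sum Lemma~\ref{lem:weights}(b) over dyadic values of $s$. This gives
\[
\E\big[w_r(X)(r/\delta(x))^{1/2};\text{ bulk}\big]\lesssim\E w_r(X).
\]
Summing over $r$ with Proposition~\ref{prop:stein}, the bulk contributes $O(\eps)$.

\emph{Near one facet: $\varrho(x)>100D$ and $\delta(x)\le100D$.} Let $i$ be the nearest facet. On $B(x,\varrho(x)/8)$, the map $\Pi$ is the projection onto the half-space $\ip{v_i}{\cdot}\ge0$. By the boundary condition, $\tilde f=f\circ\Pi$ has gradient $(\nabla f)\circ\Pi$ there. By \eqref{eq:schauder}, this gradient is Lipschitz with constant $\lesssim\Lambda$, and $|\ip{v_i}{\nabla\tilde f(X)}|\lesssim\Lambda D$. By Lemma~\ref{lem:walk}(a), $y$ is a multiple of $v_i$. A first-order expansion gives
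\[
|\mathcal E|\lesssim\Lambda D/\eps+\Lambda+1+|x|\lesssim r^{-1}w_r(X)\,D/\eps .
\]
In this region $|\ip{v_i}{X}|\le101D$. By Lemma~\ref{lem:weights}(c) and Proposition~\ref{prop:stein}, its contribution is $\lesssim\eps\sum_rr^{-2}\E w_r(X)\lesssim\eps$.

\emph{Near a corner: $\varrho(x)\le100D$.} Let $x'=\Pi X'$ and $I=\{i:\ip{v_i}{x}\le2D\}$. The vector
\[
x'-x-\eps\xi=\eps y+(x'-X')-(x-X)
\]
lies in the span of $\{v_i:i\in I\}$ and has norm $\lesssim\eps$. By Hoffman's (1952) error bound for linear inequalities, $\dist(x,\text{facet }i)\lesssim\ip{v_i}{x}$. So for a suitable constant $C\ge100$, the ball $B(x,CD)$ meets the relative interior of each facet in $I$.

Let $p$ be the value of $\nabla f$ at an $\F_0$-measurable interior point of $K$ in $B(x,D)$. The boundary condition gives $|\ip{v_i}{p}|\le\omega(x,CD)$ for $i\in I$. Hence
\[
f(x')-f(x)=\eps\ip p\xi+O\big(\eps\,\omega(x,CD)\big).
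\]
Let $r_0$ be the smallest dyadic number that is at least $\eps$. Using $\E\xi=-\eps\bar\theta$ and \eqref{eq:dom},
\[
|\mathcal E|\lesssim\omega(x,CD)/\eps+1+|x|+D\lesssim\Omega(x,CD)/\eps\lesssim\eps^{-1}(D/\eps)^3w_{r_0}(X).
\]
By Lemma~\ref{lem:weights}(a) and Proposition~\ref{prop:stein}, this region contributes $\lesssim\eps^{-1}r_0^2\lesssim\eps$. The upper bound is proved.

\emph{Step 3: the lower bound.} Choose a coordinate $j$ that does not vanish identically on $H$. By Lemma~\ref{lem:rbm}(c) and stationarity, $Z_j$ has a bounded density. Choose $R\ge1$ with $\Prob(Z_j>R)\le1/4$. Then $\Prob(\dist(Z_j,\eps\Z)\le c\eps)\le1/4+CRc\le1/2$ for small $c$. The $1$-Lipschitz function $z\mapsto\dist(z_j,\eps\Z)$ vanishes at $\eps q$, and has mean at least $c\eps/2$ at $Z$.
\end{proof}

\section{Synchronous Couplings near a Corner}\label{sec:corner}

We first study a single cone, and then combine the estimates across faces and scales.

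\subsection{Survival against Occupation}
Fix $I$ with $|I|\ge2$. Distinct facet normals are not parallel, so $K_I$ has dimension at least two. Let $\zeta$ be the driftless process in $K_I$, with covariance $\Sigma_I$. Define
\[
J(L)=\sup_{|z|\le1}\E_z\,\ell(0,L^2),\qquad G(L)=\sup_{z\in K_I}\E_z\int_0^{L^2}1(|\zeta_t|\le1)\,dt .
\]

\begin{proposition}\label{prop:cone}
There is $\gamma\in(0,1]$ such that $\big(J(L)+L^{-1}\big)G(L)\lesssim L^{-\gamma}$ for all $L\ge2$ and all such $I$.
\end{proposition}

\begin{proof}
There are finitely many sets $I$, so we fix one. The push is orthogonal to $\zeta$, so It\^o's formula for a radial function has no boundary term.

\emph{Step 1: the term $G(L)/L$.} Since the dimension is at least two, there is $p\in(0,1)$ with $(2-p)\|\Sigma_I\|<\tr\Sigma_I$. For $\psi(z)=(1+|z|^2)^{p/2}$ we then have
\[
\tr(\Sigma_I\nabla^2\psi)\ge c(1+|z|^2)^{p/2-1}.
\]
Apply It\^o's formula from the first visit to the unit ball, and use Lemma~\ref{lem:rbm}(b). This gives $G(L)\lesssim L^p$. It remains to bound $J(L)G(L)$.

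\emph{Step 2: the escape probability.} Let $R=2^M$ with $M\ge3$. Let $\Gamma_j=\{z\in K_I:|z|=2^j\}$, and let $\tau_j$ be its hitting time. For $1\le|z|\le R$, put $u(z)=\Prob_z(\tau_M<\tau_0)$. Fix a unit vector $e$ in the interior of $K_I$, and put $u_j=u(2^je)$. We claim that
\begin{equation}\label{eq:harnack}
u_j\lesssim u(z)\lesssim u_j,\qquad z\in\Gamma_j,\ 1\le j\le M,
\end{equation}
with constants that do not depend on $j$ or $M$.

The function $u$ is positive and $\Sigma_I$-harmonic in the interior of $K_I\cap\{1<|z|<R\}$. This set is connected, again because the dimension is at least two. So the interior Harnack inequality applies, with scale-invariant constants.

Take $O$ in Lemma~\ref{lem:tour}(b) to be a small ball about $2e$, and let $E_j$ be the event of that lemma rescaled by $2^j$. On $E_j$ we have $\tau_{j+1}<\tau_0$ and $\ell(0,\tau_{j+1})\le\lambda$. The Harnack inequality, or the fact that $u=1$ on $\Gamma_M$ when $j=M-1$, gives
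\begin{equation}\label{eq:tour}
\E_z\big[u(\zeta_{\tau_{j+1}});E_j\big]\gtrsim u_{j+1}\gtrsim u_j,\qquad z\in\Gamma_j,\ 1\le j<M .
\end{equation}
The left-hand side is at most $u(z)$. This proves the lower bound in \eqref{eq:harnack}. Taking $z=2^je$, it also shows that $u_{j+1}\le C_1u_j$ for a constant $C_1\ge1$.

For the upper bound, consider the sets
\[
V_j=\big\{z\in K_I:\ \tfrac34\le2^{-j}|z|\le\tfrac54,\ \dist(z,\partial K_I)\ge2^j\delta_0\big\}.
\]
Start from $\Gamma_j$ and run the process for time $4^jt_0$. By Lemma~\ref{lem:rbm}(b), for small $t_0$ it is unlikely to move by more than $2^j/4$. By Lemma~\ref{lem:rbm}(c), for small $\delta_0$ it is unlikely to stay within $2^j\delta_0$ of the boundary the whole time. So we can fix $\delta_0$ such that the process visits $V_j$ before $\tau_{j+1}$ with probability at least $1-1/(2C_1)$. The Harnack inequality gives $u\lesssim u_j$ on $V_j$. Hence $s_j=\sup_{\Gamma_j}u/u_j$ satisfies $s_j\le C+s_{j+1}/2$. Since $s_M=1$, the $s_j$ are bounded. This proves \eqref{eq:harnack}.

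\emph{Step 3: survival.} Let $v(z)=\E_z[\ell(0,\tau_M);\tau_M<\tau_0]$ and $\beta_j=\sup_{\Gamma_j}v/u$. Then $\beta_M=1$. For $z\in\Gamma_j$ with $1\le j<M$, submultiplicativity of $\ell$ and the strong Markov property give
\begin{align*}
v(z)&\le\beta_{j+1}\,\E_z\big[\ell(0,\tau_{j+1})\,u(\zeta_{\tau_{j+1}});\ \tau_{j+1}<\tau_0\big]\\
&\le\beta_{j+1}\Big(u(z)-(1-\lambda)\E_z\big[u(\zeta_{\tau_{j+1}});E_j\big]\Big)\ \le\ (1-c)\,\beta_{j+1}\,u(z).
\end{align*}
The last step uses \eqref{eq:harnack} and \eqref{eq:tour}. So $\sup_{\Gamma_1}v\lesssim R^{-c_1}u_1$ for some $c_1\in(0,1)$.

Let $a^*=\sup_{z\in\Gamma_1}\E_z\ell(0,\tau_M)$. If $\tau_0<\tau_M$, the process returns to $\Gamma_1$ before $\tau_M$. On $E_1$ we have $\ell(0,\tau_0)\le\lambda$. Therefore $a^*\le\sup_{\Gamma_1}v+(1-c)a^*$, and so $a^*\lesssim R^{-c_1}u_1$.

The process $|\zeta_t|^2-t\tr\Sigma_I$ is a martingale. Hence $\E_z\tau_M\lesssim R^2$ for $|z|\le R$, and by iteration $\Prob_z(\tau_M>L^2)\lesssim e^{-cL^2/R^2}$. Since $\ell(0,t)$ does not increase in $t$,
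\begin{equation}\label{eq:J}
J(L)\lesssim R^{-c_1}u_1+e^{-cL^2/R^2}.
\end{equation}

\emph{Step 4: occupation.} From the unit ball, the process reaches $\Gamma_1$ in bounded expected time. By \eqref{eq:harnack}, it then reaches $\Gamma_M$ before returning to the unit ball with probability $\gtrsim u_1$. So the expected time spent in the unit ball before $\tau_M$ is $\lesssim1/u_1$. By Lemma~\ref{lem:rbm}(b), a return from $\Gamma_M$ to the unit ball takes time at least $cR^2$ with probability at least $1/2$. The expected number of such returns by time $L^2$ is therefore $\lesssim1+L^2/R^2$. Thus
\[
G(L)\lesssim(1+L^2/R^2)/u_1 .
\]
Multiply this by the first term in \eqref{eq:J}, and use $G(L)\le L^2$ for the second. The escape probability $u_1$ cancels:
\[
J(L)G(L)\lesssim R^{-c_1}(1+L^2/R^2)+L^2e^{-cL^2/R^2}.
\]
For large $L$, choose $R$ of order $L^{1-c_1/4}$. The right-hand side is then $\lesssim L^{-c_1/4}$.
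\end{proof}

\subsection{One Change of Scale}
Let $\eta=\gamma/12$. Choose $\kappa\ge3$ such that, for every $I$, we have $|P_Iz|\le(\kappa-2)r$ whenever $0\le\ip{v_i}{z}\le r$ for all $i\in I$. For $|I|\ge2$ and dyadic $r,L$, define
\[
A=A(I,r,L)=\{x\in K:\ \ip{v_i}{x}\le r\text{ for }i\in I,\quad\ip{v_i}{x}>L^2r\text{ for }i\notin I\}.
\]
We use the time horizon $t_*=(\kappa Lr)^2$ and the radius $\rho=L^\eta\sqrt{t_*}$. We take $L$ so large that $L^2r>4\rho$.

\begin{lemma}\label{lem:scale}
For each large $L$ there are $C_L,c_L>0$ such that, for $C_L\eps\le r\le c_L$,
\begin{align}
\Omega(x,r)&\lesssim\big(J(L)+L^{-1}\big)L^{3\eta}\,w_{Lr}(x),\qquad x\in A,\label{eq:decay}\\
\E[w_{Lr}(X);\Pi X\in A]&\lesssim L^{3\eta}\big(L^{-2}G(L)+L^{-3}\big)\,\E w_{Lr}(X).\label{eq:occ}
\end{align}
The implied constants do not depend on $L$. Consequently,
\begin{equation}\label{eq:onestep}
\E[\Omega(\Pi X,r);\Pi X\in A]\lesssim L^{-2-\gamma/2}\,\E w_{Lr}(X).
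\end{equation}
\end{lemma}

\begin{proof}
Inequality \eqref{eq:onestep} follows from the other two and Proposition~\ref{prop:cone}.

\emph{Proof of \eqref{eq:decay}.} Fix $x\in A$ and write $\bar\omega=\omega(x,3\rho)$. The ball $B(x,3\rho)$ meets no facet outside $I$. It contains a neighborhood of $x-P_Ix$, which lies on every facet in $I$, so it meets the relative interior of each of them. By the boundary condition, $|P_I\nabla f|\lesssim\bar\omega$ on $B(x,3\rho)\cap\operatorname{int}K$.

Let $z\in B(x,r)\cap\operatorname{int}K$, and let $e$ be a unit vector. Run $Z$ from $z$ and $Z'$ from $z+se$ with the same noise, where $s>0$ is small. Let $\tau$ be the minimum of $t_*$ and the exit time of $Z$ from $B(z,\rho)$. By Lemma~\ref{lem:rbm}(b), applied with a high moment, $\Prob(\tau<t_*)\lesssim L^{-1}$. Optional stopping in Lemma~\ref{lem:poisson} and Lemma~\ref{lem:rbm}(a) give
\begin{equation}\label{eq:couple}
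f(z+se)-f(z)=\E\big[f(Z'_\tau)-f(Z_\tau)\big]+O(st_*).
\end{equation}

Suppose first that $P_Ie=e$. Up to time $\tau$, the two processes differ only through their $P_I$-components, which are reflected Brownian motions in $K_I$. Let $\ell$ refer to that flow. Divide \eqref{eq:couple} by $s$ and let $s\downarrow0$. By the reverse Fatou lemma,
\[
|\ip{e}{\nabla f(z)}|\lesssim\bar\omega\,\E\ell(0,\tau)+t_*\le\bar\omega\big(\E\ell(0,t_*)+\Prob(\tau<t_*)\big)+t_* .
\]
Removing the drift changes the law of the driving path on $[0,t_*]$ by $O(\sqrt{t_*})$ in total variation. This is $O(L^{-1})$ if $c_L$ is small. Since $|P_Iz|\le\kappa r$, Brownian scaling gives $\E\ell(0,t_*)\le J(L)+O(L^{-1})$. Thus
\[
|P_I\nabla f(z)|\lesssim(J(L)+L^{-1})\bar\omega+t_* .
\]

Suppose next that $P_Ie=0$. Then $Z'=Z+se$ up to time $\tau$. The function $g=(f(\cdot+se)-f)/s$ has oscillation at most $\bar\omega$ on $K\cap B(x,2\rho)$, and \eqref{eq:couple} reads $g(z)=\E_zg(Z_\tau)+O(t_*)$. Extend $g$ from $K\cap B(x,2\rho)$ to a function $\bar g$ on $K$ with the same range. Then
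\[
g(z)=\E_z\bar g(Z_{t_*})+O(L^{-1}\bar\omega+t_*).
\]
By Lemma~\ref{lem:rbm}(d), the expectation varies by $O(L^{-1}\bar\omega)$ as $z$ ranges over $B(x,r)\cap K$. Let $s\downarrow0$. Together, the two cases give
\[
\omega(x,r)\lesssim(J(L)+L^{-1})\,\omega(x,3\rho)+t_* .
\]
If $c_L\le L^{-2}$, then $t_*+r(1+r+|x|)\lesssim L^{-1}\rho(1+\rho+|x|)$. Hence $\Omega(x,r)\lesssim(J(L)+L^{-1})\Omega(x,3\rho)$, and \eqref{eq:dom} gives \eqref{eq:decay}.

\emph{Proof of \eqref{eq:occ}.} Write $w=w_{Lr}$. Take $n=\lfloor t_*/\eps^2\rfloor$, and let $U$ and $D^*$ be as in Lemma~\ref{lem:disp} for these $n$ steps. Let $\mathcal N$ be the fraction of steps $k<n$ at which $\Pi X_k\in A$. By stationarity and temperedness, the left-hand side of \eqref{eq:occ} is
\[
\lesssim\E\big[w(X)\,(1+U/(Lr))^3\,\mathcal N\big].
\]
By Lemma~\ref{lem:disp} with a high moment and Lemma~\ref{lem:weights}(a), the event $U>\rho$ contributes $\lesssim L^{-3}\E w(X)$. On $\{U\le\rho\}$, the factor $(1+U/(Lr))^3$ is $\lesssim L^{3\eta}$.

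Let $\sigma>0$ be a small number, to be chosen depending on $L$. By Lemma~\ref{lem:weights}(a), $\E[w(X);D>\sigma r]\le L^{-3}\E w(X)$ once $r/\eps$ is large enough. It therefore suffices to show that
\begin{equation}\label{eq:cond}
\E[\mathcal N;U\le\rho\mid\F_0]\lesssim L^{-2}G(L)+L^{-3}\qquad\text{on }\{D\le\sigma r\}.
\end{equation}

Take $r/\eps$ large and $r$ small, depending on $L$ and $\sigma$. By Donsker's theorem for triangular arrays, we can couple the walk $\eps\sum_{l<t/\eps^2}\xi_l$ with a Brownian motion $W$ of covariance $\Sigma$, independent of $\F_0$, so that they stay within $\sigma r$ of each other on $[0,t_*]$ with probability at least $1-L^{-3}$. The drift of the walk is negligible because $t_*/r=\kappa^2L^2r$ is small. By Lemma~\ref{lem:disp}, also $D^*\le2\sigma r$ with conditional probability at least $1-L^{-3}$.

Let $\zeta$ be the driftless process in $K_I$ driven by $P_IW$ and started at $P_I\Pi X$. Let $Y'$ be its push. By Lemma~\ref{lem:rbm}(b), the total variation of $Y'$ on $[0,t_*]$ is $\lesssim L^4r$ with probability at least $1-L^{-3}$. We work on the intersection of these three events with $\{U\le\rho,\ \mathcal N>0\}$.

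On that event, $\ip{v_i}{X_k}>L^2r-3\rho>D_k$ for all $i\notin I$ and $k\le n$. So only the facets in $I$ push. Regard $X_k$ as a step process $X(t)$ with steps of length $\eps^2$, and let $\hat Y$ be its cumulative push. Then $\hat Y-Y'$ differs from $P_IX(\cdot)-\zeta$ by $O(\sigma r)$.

When the queue is pushed along $v_i$, we have $\ip{v_i}{P_IX(t)-\zeta_t}\le2D^*$, by Lemma~\ref{lem:walk} and $\zeta_t\in K_I$. Also $\ip{\zeta_t-P_IX(t)}{dY'_t}\le D^*|dY'_t|$, because $P_IX(t)$ is within $D^*$ of $K_I$. Hence, for $t\le n\eps^2$,
\[
|\hat Y_t-Y'_t|^2\le2\int_{(0,t]}\ip{\hat Y_s-Y'_s}{d\hat Y_s-dY'_s}\lesssim\sigma r\,(\rho+L^4r).
\]
For $\sigma$ small enough in terms of $L$, it follows that $|P_IX(t)-\zeta_t|\le r$ and $D^*\le r$. Then $\Pi X(t)\in A$ forces $|\zeta_t|\le\kappa r$. By scaling, the expected fraction of $[0,t_*]$ that $\zeta$ spends in this ball is at most $L^{-2}G(L)$. This proves \eqref{eq:cond}.
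\end{proof}

\subsection{Summing over Scales}
\begin{proof}[Proof of Proposition~\ref{prop:stein}]
For dyadic $r$, let $\mu(r)=r^{-2}\E\Omega(\Pi X,r)$. Then
\begin{equation}\label{eq:mu}
r^{-2}\E w_r(X)=\sum_{k\ge0}2^{-k}\mu(2^kr),\qquad\mu(r)\lesssim1+r^{-2},
\end{equation}
where the second bound uses $\E|X|\lesssim1$. So it is enough to bound $\sum_{\eps\le r\le1}\mu(r)$. If $F=1$, then $\mu(r)=0$ for $r<1$. Assume $F\ge2$.

We will choose large dyadic numbers $L_0,\dots,L_{F-2}$. Put $Q_0=1$ and $Q_{j+1}=L_j^2Q_j$. Suppose that $r<1$ and $\Omega(x,r)\ne0$. The sets
\[
I_j=\{i:\ip{v_i}{x}\le Q_jr\},\qquad0\le j\le F-1,
\]
increase with $j$ and have between $2$ and $F$ elements. So $I_j=I_{j+1}$ for some $j\le F-2$, which means that $x\in A(I_j,Q_jr,L_j)$. Also $\Omega(x,r)\le\Omega(x,Q_jr)$.

Apply \eqref{eq:onestep} and sum over the finitely many possible sets $I_j$. With a constant $C_2$ that does not depend on the $L_j$,
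\[
\mu(r)\le C_2\sum_{j=0}^{F-2}Q_j^2L_j^{-\gamma/2}\sum_{k\ge0}2^{-k}\mu(2^kL_jQ_jr),\qquad C_*\eps\le r\le c_* .
\]
Here $C_*$ and $c_*$ depend on the $L_j$ but not on $\eps$. Since $Q_j$ depends only on $L_0,\dots,L_{j-1}$, we can choose the $L_j$ one after another so that $C_2Q_j^2L_j^{-\gamma/2}\le1/(4F)$. They are fixed from now on.

Let $S$ be the sum of $\mu(r)$ over dyadic $r\in[C_*\eps,c_*]$. It is finite. By \eqref{eq:mu}, $\mu\lesssim1$ above $c_*$. Summing the last display gives
\[
S\le\frac14\sum_{k\ge0}2^{-k}\big(S+C(1+k)\big)\le\frac S2+C .
\]
So $S\lesssim1$. There are boundedly many dyadic scales in $[\eps,C_*\eps]$. For each of them $\mu(r)\lesssim S$, because $\Omega$ increases in $r$. There are also boundedly many in $[c_*,1]$. This completes the proof.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
We have shown that the reflected Brownian approximation of MaxWeight is accurate to a bounded number of jobs in steady state, whatever the bottleneck structure. The upper bound uses the queue only through Lemma~\ref{lem:walk}, so it applies to any stationary chain with those properties. No formula for the stationary law, the Poisson solution or the corner exponents is needed.

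Several questions remain. Our constants are not explicit, and we do not know how they grow with the number of queues. We assumed bounded inputs and a single heavy-traffic parameter. We have not obtained the sharp rate in the Kolmogorov distance. Finally, the reflection is normal in the Euclidean metric, although it is generally oblique after the noise is made isotropic. The contraction in Lemma~\ref{lem:rbm}(a) depends on this.

\appendix
\section{Proofs of the Preliminary Lemmas}

\subsection{Proof of Lemma~\ref{lem:walk}}
Write $q=q(k)$, $q'=q(k+1)$, $q_K$ for the nearest point of $K$ to $q$, and $d=|q-q_K|$. The function $\varphi$ is a maximum of finitely many linear functions. So Hoffman's bound gives $\varphi(q)-\ip\nu q\ge cd$. By (A2), $\ip\theta q\ge c|q|-Cd$. Since taking positive parts does not increase the norm, for small $\eps$ we get
\[
\E[|q'|^2-|q|^2\mid\F_k]\le2\ip{\nu-\eps\theta}{q}-2\varphi(q)+C\le-c\eps|q|+C .
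\]
This drift inequality gives the existence of stationary distributions and the bound $\E|q|\lesssim1/\eps$.

Since $q_K\ge0$, we have $|q'-q_K|\le|q-q_K+a-s|$. Also $\E[\ip{q_K}{s}\mid\F_k]\le\varphi(q_K)=\ip\nu{q_K}$. Hence
\[
\E[\dist(q',K)^2\mid\F_k]\le d^2-2\big(\varphi(q)-\ip\nu q\big)+C\eps d+C\le d^2-cd+C .
\]
So $d$ has bounded increments and a drift at most $-c$ when it is large. This gives (c).

Write $q'=q+a-s+\chi$, where $\chi\ge0$ is bounded, and $\chi_j>0$ only if $q_j\le C$. Let $e_j$ be the $j$th coordinate vector. Then
\[
Pq'=Pq+\xi_k+(b_m-Ps)+\sum_j\chi_jPe_j .
\]
Each of the finitely many vectors $b_m-Ps$, $s\in\mathcal S(m)$, and $Pe_j$ has nonnegative inner product with every point of $K$. By Farkas' lemma, we can fix for each of them a representation as a nonnegative combination of the $v_i$. This defines the $y_{k,i}$.

For the MaxWeight schedule,
\[
\ip{b_m-Ps}{q_K}=\varphi_m(q_K)-\varphi_m(q)+\ip{s}{q-q_K}\lesssim d .
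\]
If $\chi_j>0$, then $\ip{Pe_j}{q_K}\le q_j+d\lesssim1+d$. All the numbers $\ip{v_i}{q_K}$ are nonnegative, so $y_{k,i}>0$ implies $\ip{v_i}{q_K}\lesssim1+d$. Since $\Pi X_k=\eps q_K$, parts (a) and (b) follow when $C_0$ is large. \qed

\subsection{Proof of Lemma~\ref{lem:disp}}
All norms are conditional on $\F_0$. By Lemma~\ref{lem:walk}(c), $\E[e^{cD_k/\eps}\mid\F_0]\le e^{cD/\eps}+C$. Summing over $k\le n$ gives the bound on $D^*$. In particular $\|D^*\|_j\lesssim r+D$.

Let $x=\Pi X$ and $V=\max_{k\le n}|X_k-x|$. Let $Y^*$ be the last term in the definition of $U$, and let $S^*=\max_{k\le n}|\eps\sum_{l<k}\xi_l|$. Then $\|S^*\|_j\lesssim r$. Pairing \eqref{eq:walk} with an interior point of $K$ gives $Y^*\lesssim V+D+S^*$.

If $y_{k,i}>0$, then $\ip{X_k-x}{v_i}\le D_k$. Expanding $|X_{k+1}-x|^2$ and summing therefore gives
\[
V^2\lesssim D^2+r^2+D^*Y^*+\max_{k\le n}\Big|\eps\sum_{l<k}\ip{X_l-x}{\xi_l}\Big| .
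\]
By Burkholder's inequality and $|\E\xi_l|\lesssim\eps$, the last term has $L^j$ norm $\lesssim r\|V\|_{2j}$. So
\[
\|V\|_{2j}^2\lesssim(r+D)^2+(r+D)\|V\|_{2j}.
\]
The norm is finite because the steps are bounded, and the claim follows. \qed

\subsection{Proof of Lemma~\ref{lem:weights}}
(a) Extend the stationary chain to negative times. Let $k^*$ be the smallest $k\ge0$ with $D_{-k}\le d_0\eps$. By Lemma~\ref{lem:walk}(c) and stationarity, $k^*$ is finite almost surely, and $\Prob(k^*=k\mid\F_{-k})\lesssim(1-c')^k$. On $\{k^*=k\}$ we have $D/\eps\lesssim1+k$ and $w(X)\lesssim(1+k)^pw(X_{-k})$. Sum over $k$ and use $\E w(X_{-k})=\E w(X)$.

(b) We may assume $s\le r$. Take $n$ and $U$ as in Lemma~\ref{lem:disp}. Put $z_k=\ip{v_i}{X_k}$ and $\chi_k=1(|z_k|\le s)$. The function $\psi(z)=(s^2+z^2)^{1/2}$ is convex and $1$-Lipschitz, with $\psi''\gtrsim1/s$ for $|z|\lesssim s$. Therefore
\[
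\psi(z_{k+1})-\psi(z_k)\ge\eps\psi'(z_k)\ip{v_i}{\xi_k}+\frac{c\eps^2}{s}\chi_k\ip{v_i}{\xi_k}^2-\eps\sum_ly_{k,l}.
\]
Sum over $k<n$, and replace $\ip{v_i}{\xi_k}$ and its square by their means. The mean of the square is at least $c$ by (A3). The two resulting martingales have $L^2$ norm $\lesssim r$. Conditionally on $\F_0$, we obtain
\[
\Big\|\frac{\eps^2}{s}\sum_{k<n}\chi_k\Big\|_2\lesssim r+\|U\|_2\lesssim r+D .
\]
By stationarity, temperedness and the conditional Cauchy--Schwarz inequality,
\[
\E[w(X)\chi_0]\lesssim\E\Big[w(X)(1+U/r)^p\,\frac1n\sum_{k<n}\chi_k\Big]\lesssim\frac sr\,\E\big[w(X)(1+D/r)^{p+1}\big].
\]
Now apply (a).

(c) The function $\tilde w(x)=w(x)(1+|\ip{v_i}{x}|/\eps)^{-2}$ is tempered at scale $\eps$. The left-hand side of (c) is $\lesssim\E[\tilde w(X)(D/\eps)^3]$, which is $\lesssim\E\tilde w(X)$ by (a). Summing (b) over $s=2^k\eps$ gives $\E\tilde w(X)\lesssim(\eps/r)\E w(X)$. \qed

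\subsection{Proof of Lemma~\ref{lem:rbm}}
Part (a) holds because $\ip{\zeta-\zeta'}{dY-dY'}\le0$. For (b), apply It\^o's formula to $|\zeta_t-\zeta_0|^2$, whose boundary term is nonpositive, and use Burkholder's inequality. Then bound the push by pairing with an interior point, as in Lemma~\ref{lem:disp}. For (c), apply It\^o's formula to $(s^2+z^2)^{1/2}$, where $z$ is the signed distance to the hyperplane, and use (b).

For (d), drive both copies by the same noise. Give the second an extra drift of size $|z-z'|/t$, directed toward the first, until they meet. By the inequality used for (a), they meet by time $t$. By Girsanov's theorem, the extra drift has relative entropy $\lesssim|z-z'|^2/t$. Pinsker's inequality finishes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:tour}}
Consider the product, in a fixed order, of the orthogonal projections onto the hyperplanes of the facets. Its norm is less than one. Indeed, a vector whose norm is preserved lies in all these hyperplanes, and the cone is pointed. Let $\lambda$ be the largest such norm over $K$ and the cones $K_I$.

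Choose a driving path that takes the solution into the interior. From there it goes to a relative interior point of the first facet, pushes against that facet, and returns to the interior. It then does the same for each remaining facet in order. In case (b), choose the route inside $\{1/2<|z|<2\}$, ending with a crossing of the sphere of radius $2$ inside $O$. This is possible because the dimension is at least two.

The solution depends continuously on the starting point and the driving path (Tanaka 1979). So for all nearby data there are successive time intervals on each of which exactly one facet is touched, with a strictly positive push. No facet is touched between these intervals. On each interval, the flow near the solution is that of a half-space. It erases the normal component of a small perturbation and preserves the tangential component. Hence $\ell\le\lambda$ over the whole route.

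Brownian motion gives positive probability to every uniform neighborhood of a continuous path starting at zero. Compactness of the set of starting points makes the lower bound uniform. \qed

\subsection{Proof of Lemma~\ref{lem:poisson}}
Radial functions have no boundary term, and $\ip{\bar\theta}{x}\ge c|x|$ on $K$. Using powers of $1+|x|^2$ as Lyapunov functions, a stationary law exists and has finite moments. In addition, the hitting time of a large fixed ball has mean $\lesssim1+|x|$.

Let $\sigma_1<\sigma_2<\cdots$ be successive visits to that ball, each being the first visit at least one time unit after the previous one. The conditional mean of $\sigma_{k+1}-\sigma_k$ is bounded. By Lemma~\ref{lem:tour}(a), $\E_x\ell(0,\sigma_k)\le(1-c)^{k-1}$. So $\int_0^\infty\E_x\ell(0,t)dt\lesssim1+|x|$. Integrating along the segment from $x$ to $x'$, synchronously coupled copies satisfy
\[
\int_0^\infty\E|Z^x_t-Z^{x'}_t|\,dt\lesssim(1+|x|+|x'|)\,|x-x'| .
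\]
This gives uniqueness of the stationary law, finiteness of $f$, and the gradient bound. The martingale property follows from the Markov property.

In the interior, $f$ agrees on small balls with the solution of the corresponding Dirichlet problem. So it is smooth and solves the equation there.

Near a relative interior point of a facet, mollify $f$ and $h$ in the tangential variables. The martingale property persists locally, by translation invariance. All tangential derivatives of the mollified $f$ are Lipschitz. The equation then bounds its higher normal derivatives, one order at a time, so it is smooth up to the facet. By It\^o's formula, the integral of its normal derivative against the push vanishes. The push starts immediately when $Z$ starts on the facet, so that normal derivative is zero. The local Schauder estimates for oblique derivative problems (Gilbarg and Trudinger 2001, Section~6.7) are uniform in the mollification. They give the stated regularity and boundary condition for $f$.

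For \eqref{eq:schauder}, note that $B(x,\varrho(x)/2)$ meets at most one facet. Let $p$ be the gradient of $f$ at an interior point of $K$ in this ball. If the ball meets a facet, replace $p$ by its tangential part. By the boundary condition, this changes $p$ by at most $\omega(x,r)$.

The function $g=f-f(x)-\ip{p}{\cdot-x}$ satisfies the same boundary condition, and $|g|\lesssim r\,\omega(x,r)$ on the ball. Also $\G g=\E h(Z)-h+\ip{\bar\theta}{p}$ is $1$-Lipschitz and is $O(1+|x|)$ there. The scaled interior and boundary Schauder estimates bound the left-hand side of \eqref{eq:schauder} by $C(\omega(x,r)/r+1+|x|)$. \qed

\section{Proof of Corollary~\ref{cor:switch}}\label{app:cor}
(a) Let $p(x)=\exp(-2\ip\theta x/\sigma^2)$, and let $h$ be smooth and $1$-Lipschitz. Then $p\,\G f=\frac{\sigma^2}{2}\operatorname{div}(p\nabla f)$. Integrate over $K$ against a cutoff that vanishes near infinity and within distance $s$ of the faces of codimension two. The facets contribute nothing, by the boundary condition. Near those faces the cutoff has gradient $O(1/s)$ on a set of locally $O(s^2)$ volume, and $|\nabla f|\lesssim1+|x|$. Removing the cutoff gives $\int_K(\E h(Z)-h)\,p=0$, which identifies $\pi$.

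(b) Here $\theta=\nu$. The matrix $\nu$ is a convex combination of all the permutation matrices with positive weights. So a nonnegative matrix $x$ belongs to $K$ exactly when all permutations have the same weight. Equivalently, $x_{ij}=\alpha_i+\beta_j$ with $\alpha,\beta\ge0$, and this representation is unique if we require $\min_i\alpha_i=0$. In these coordinates $\ip\nu x=\sum_i\alpha_i+\sum_j\beta_j$.

Up to null sets, $K$ is the union of $n$ congruent linear images of $\R_+^{2n-1}$, one for each position of the zero in $\alpha$. By (a), the zero is uniformly placed under $\pi$, and the other $2n-1$ coordinates are i.i.d.\ exponential with mean $\sigma^2/2$. The same description holds with rows and columns exchanged.

By memorylessness, the vector $(\Upsilon_l-\min_{l'}\Upsilon_{l'})_{l\le2n}$ is an equal mixture of these two descriptions. This identifies the law of $Z$. Each entry of $Z$ has mean $\sigma^2(1-1/(2n))$, and Theorem~\ref{thm:main} gives both claims. \qed

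\section*{References}
\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{1pt}\setlength{\parsep}{0pt}}
\item Andres S (2009) Pathwise differentiability for SDEs in a convex polyhedron with oblique reflection. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45:104--116.
\item Arnaudon M, Thalmaier A, Wang FY (2006) Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. \emph{Bull. Sci. Math.} 130:223--233.
\item Avellaneda M, Lin FH (1987) Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40:803--847.
\item Barbour AD (1990) Stein's method for diffusion approximations. \emph{Probab. Theory Related Fields} 84:297--322.
\item Braverman A (2022) The prelimit generator comparison approach of Stein's method. \emph{Stochastic Systems} 12:181--204. arXiv:2102.12027.
\item Braverman A, Dai JG (2017) Stein's method for steady-state diffusion approximations of $M/Ph/n+M$ systems. \emph{Ann. Appl. Probab.} 27:550--581.
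\item Braverman A, Scully Z (2024) Diffusion approximation error for queueing systems with general primitives. arXiv:2407.12716, revised version.
\item Burdzy K (2009) Differentiability of stochastic flow of reflected Brownian motions. \emph{Electron. J. Probab.} 14:2182--2240.
\item Eryilmaz A, Srikant R (2012) Asymptotically tight steady-state queue length bounds implied by drift conditions. \emph{Queueing Systems} 72:311--359.
\item Gilbarg D, Trudinger NS (2001) \emph{Elliptic Partial Differential Equations of Second Order}. Springer.
\item G\"otze F (1991) On the rate of convergence in the multivariate CLT. \emph{Ann. Probab.} 19:724--739.
\item Gurvich I (2014) Diffusion models and steady-state approximations for exponentially ergodic Markovian queues. \emph{Ann. Appl. Probab.} 24:2527--2559.
\item Hajek B (1982) Hitting-time and occupation-time bounds implied by drift analysis with applications. \emph{Adv. Appl. Probab.} 14:502--525.
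\item Hoffman AJ (1952) On approximate solutions of systems of linear inequalities. \emph{J. Res. Nat. Bur. Standards} 49:263--265.
\item Hurtado-Lange D, Maguluri ST (2022) Heavy-traffic analysis of queueing systems with no complete resource pooling. \emph{Math. Oper. Res.} 47:3129--3155.
\item Hurtado-Lange D, Varma SM, Maguluri ST (2022) Logarithmic heavy traffic error bounds in generalized switch and load balancing systems. \emph{J. Appl. Probab.} 59:652--669.
\item Jhunjhunwala PR, Maguluri ST (2022) Heavy traffic queue length distribution without resource pooling in an input-queued switch. \emph{ACM SIGMETRICS Performance Evaluation Review} 50(2).
\item Kang WN, Williams RJ (2007) An invariance principle for semimartingale reflecting Brownian motions in domains with piecewise smooth boundaries. \emph{Ann. Appl. Probab.} 17:741--779.
\item Kang WN, Williams RJ (2012) Diffusion approximation for an input-queued switch operating under a maximum weight matching policy. \emph{Stochastic Systems} 2:277--321.
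\item Lu Y, Zhu Y (2026) An AI-assisted solution to the signed BAR conjecture: Uniqueness in the Harrison--Reiman class and a completely-$\mathcal S$ class obstruction. arXiv:2607.03639.
\item Maguluri ST, Srikant R (2016) Heavy traffic queue length behavior in a switch under the MaxWeight algorithm. \emph{Stochastic Systems} 6:211--250.
\item Shah D, Wischik D (2012) Switched networks with maximum weight policies: Fluid approximation and multiplicative state space collapse. \emph{Ann. Appl. Probab.} 22:70--127.
\item Stolyar AL (2004) MaxWeight scheduling in a generalized switch: State space collapse and workload minimization in heavy traffic. \emph{Ann. Appl. Probab.} 14:1--53.
\item Tanaka H (1979) Stochastic differential equations with reflecting boundary condition in convex regions. \emph{Hiroshima Math. J.} 9:163--177.
\item Tassiulas L, Ephremides A (1992) Stability properties of constrained queueing systems and scheduling policies for maximum throughput in multihop radio networks. \emph{IEEE Trans. Automat. Control} 37:1936--1948.
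\item Varma SM, Jhunjhunwala P, Hurtado-Lange D, Maguluri ST (2026) Transform method for stochastic processing and matching networks. arXiv:2607.22618.
\item Zhou X, Shroff N (2020) A note on Stein's method for heavy-traffic analysis. Preprint.
\end{list}

\end{document}
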